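\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\sgn}{\operatorname{sgn}}

\begin{document}

\title[Unbounded Sobolev norms for Hartree equations on $\R$]{Unbounded growth of Sobolev norms of solutions to Hartree Equations on $\R$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Hartree equation on the real line can be weakly turbulent. For a generic smooth, even, integrable potential of mean zero, and for generic smooth initial data, every $H^s$ norm of the solution with $s>1$ is unbounded. Along a sequence of times, it grows faster than a power of $\log t$. For generic rough data, the norms with $0<s<1$ are unbounded as well. The first result also holds for generic non-negative potentials which vanish at infinity. The proof combines two constructions. One is an approximate solution in which an oscillating soliton converts low-frequency radiation into high-frequency radiation. The other is a closing lemma, which makes an approximate solution exact by a small change of the potential and the data, with no stability analysis.
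\end{abstract}
\maketitle

\section{Introduction.}

\subsection{The problem and the main results:}
We consider the Hartree equation
\begin{equation}\label{eq:H}
\begin{cases}
iu_t+\Delta u=(V*|u|^2)u,\quad x\in\R,\ t\in\R,\\
u|_{t=0}=\Phi,
\end{cases}
\end{equation}
where $V$ is real and even. By conservation of mass and energy, the $L^2$ and $H^1$ norms of a finite-energy solution stay bounded. For $V\in L^1$ with $V\geq0$, Sohinger \cite{So} proved that
$$\|u(t)\|_{H^s}\lesssim(1+|t|)^{\frac s3+},\qquad s\geq1.$$
The sign condition can be dropped when the mass is small \cite[Remark 1.1]{So}. This leaves the question of whether the norms can grow at all. We show that they can.

Let $W^{\infty,1}$ be the space of functions whose derivatives of all orders $n\geq0$ are integrable. We work in the Fr\'echet spaces
$$\mathcal V_0:=\Big\{V\in W^{\infty,1}:\ V\text{ real and even},\ \int V=0\Big\},\qquad H^\infty:=\bigcap_sH^s,\qquad H^{1-}:=\bigcap_{s<1}H^s.$$
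A property is \emph{generic} if it holds on a dense $G_\delta$ set.

\begin{theorem}[Growth above the energy norm]\label{T1}
For generic $V\in\mathcal V_0$, the solution of \eqref{eq:H} with generic data $\Phi\in H^\infty$ satisfies
\begin{equation}\label{eq:growth}
\limsup_{t\to+\infty}\frac{\|u(t)\|_{H^s}}{(\log t)^{(s-1)/250}}=\infty\qquad\text{for every }s>1.
\end{equation}
\end{theorem}

\begin{theorem}[Growth below the energy norm]\label{T2}
For generic $V\in\mathcal V_0$, the solution of \eqref{eq:H} with generic data $\Phi\in H^{1-}$ satisfies $\sup_{t>0}\|u(t)\|_{H^s}=\infty$ for every $s\in(0,1)$.
\end{theorem}

For these potentials, the only $s\geq0$ for which all $H^s$ solutions are bounded in $H^s$ are therefore $s=0$ and $s=1$. The data can be taken arbitrarily small, so Theorem \ref{T1} lies in the range of the upper bound of \cite{So}.

Let $\mathcal V_+$ be the set of smooth even $V\geq0$ which tend to zero at infinity together with all of their derivatives. We give it the topology of the $C^n$ norms.

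\begin{theorem}[Defocusing potentials]\label{T3}
Theorem \ref{T1} remains true with $\mathcal V_+$ in place of $\mathcal V_0$.
\end{theorem}

\begin{remark}
Growth thus occurs once either of the hypotheses $V\in L^1$, $V\geq0$ is removed. We do not decide what happens when both hold. We also obtain no pointwise decay rate for $V$, and the exponent $1/250$ is not optimized.
\end{remark}

\subsection{Motivation and earlier results:}
Growth of $\|u(t)\|_{H^s}$ for $s>1$ measures a transfer of energy to high frequencies. Polynomial upper bounds go back to Bourgain \cite{B1} and Staffilani \cite{St}. More recent ones can be found in \cite{BPTV,KRS}. For the integrable equation, $V=\pm\delta$, Koch and Tataru \cite{KT} proved that all norms with $s>-1/2$ stay bounded. Ifrim and Tataru obtained global bounds for small solutions of non-integrable defocusing cubic equations on $\R$ \cite{IT1}, and long-time bounds without the defocusing assumption \cite{IT2}.

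The existence of unbounded orbits was raised by Bourgain \cite{B2}. Large finite growth on $\mathbb T^2$ was found in \cite{CKSTT}. Unbounded orbits were then constructed for modified nonlinearities on $\mathbb T^2$ \cite{H}, for the cubic NLS on $\R\times\mathbb T^2$ \cite{HPTV}, and recently on $\mathbb T^2$ itself \cite{C1}. These works use resonances between waves which cannot leave each other.

On the line, unbounded orbits are known for the Szeg\H{o} equation \cite{Po}, the half-wave equation \cite{C2}, and the Calogero--Moser derivative NLS \cite{GL,HK}. The first two have no dispersion, and in the third the energy does not control the $H^1$ norm. As far as we know, no unbounded orbit of \eqref{eq:H} was known for an integrable or decaying potential.

We borrow several ideas. Hani \cite{H} used Baire's theorem to pass from instability near a dense set of data to unbounded orbits. Fitting the equation to a prescribed solution is in the spirit of \cite{B1,T}. The exact motion of a soliton in a harmonic trap is a form of Kohn's theorem \cite{Ko,GPV}. Resonant emission by an oscillating bound state is the mechanism of \cite{SW}, and the use of analyticity in a slow time to reach exponential accuracy follows \cite{Ne}.

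\subsection{Main ideas of the proofs:}

\subsubsection{Systems and the closing lemma:}
By placing bumps of $V$ far from the origin, one can make \eqref{eq:H} imitate any finite system of coupled Hartree equations. We use this to remove the error of an approximate solution. The error is written as a missing potential, and this potential is supplied by new components of tiny mass. The old components then solve \emph{linear} equations with real potentials, so errors grow only polynomially. Hence an error of size $T^{-p}$ on $[0,T]$ is acceptable, whereas Gronwall's inequality would require $e^{-CT}$.

\subsubsection{The frequency converter:}
A soliton and its mirror image oscillate slowly in a weak harmonic trap, which is generated by two more solitons at rest. They cross with relative speed $2v$. If they are coupled by a potential with wavenumber $\Omega/2v$, each crossing forces them at the time frequency $\Omega$. We use three such frequencies, $\Omega_1\ll\Omega_2\ll\Omega_3=N^2$. At each crossing the soliton absorbs a pulse at $\Omega_2$ and emits pulses at $\Omega_1$ and $\Omega_3$. The amplitudes are chosen so that it recovers its mass and energy, and the crossing can be repeated.

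The pulses are exponentially small, so exponentially many crossings are needed. Since $\widehat V$ vanishes near zero, the accumulated radiation evolves linearly. The exponentially small emission amplitude is bounded from below by analytic continuation in the potential.

\medskip
\noindent\textbf{Organization of the paper:}
Section 2 collects notation and known facts. In Section 3, we state the converter as Proposition \ref{P:conv}, deduce the theorems from it, and prove the closing lemma. Sections 4 and 5 construct the converter. The lower bound on the emission amplitude is proved in Appendix A.

\section{Notation and known facts.}

We write $\widehat f(\xi)=\int e^{-ix\xi}f(x)\,dx$ and $\check f(x)=f(-x)$. The projection to $|\xi|>K$ is $P_{>K}$. For a holomorphic function, $f^*(z):=\overline{f(\bar z)}$. If $iu_t+\Delta u=Wu+f$ with $W$ real, then
\begin{equation}\label{eq:cont}
\partial_t|u|^2+\partial_x\mathsf j(u)=2\im(\bar uf),\qquad \mathsf j(u):=2\im(\bar uu_x).
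\end{equation}

Suppose that $V$ and its derivatives are bounded. Then \eqref{eq:H} is globally well-posed in $L^2$ and preserves every $H^s$, $s\geq0$. By Gronwall's inequality, on a fixed time interval the solution in $L^2$ depends continuously on $(V,\Phi)\in L^\infty\times L^2$ and on a source term in $L^1_tL^2_x$.

Let $\mathcal G$ be the set of real even functions whose Fourier transform is compactly supported and of Gevrey order $1.0005$. Each $f\in\mathcal G$ is entire, and
\begin{equation}\label{eq:gev}
|f(x)|\lesssim\exp\big(C|\im x|-|\re x|^{0.999}\big).
\end{equation}
We fix $g\in\mathcal G$ such that $0\le\widehat g\le1$, $\widehat g=1$ on $[-\frac12,\frac12]$, and $\widehat g=0$ outside $[-1,1]$. The elements of $\mathcal G$ whose Fourier transform vanishes near $0$ are dense in $\mathcal V_0$. To see this, approximate by compactly supported functions of mean zero, multiply the Fourier transform by $\widehat g(\xi/B)-\widehat g(B\xi)$, and let $B\to\infty$.

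We use the following facts about the soliton $Q_*=\sqrt2\operatorname{sech}$ of the focusing cubic NLS \cite{W}. The operator $-\Delta+1-3Q_*^2$ is invertible on even functions, and positive definite on even functions orthogonal to $Q_*$. For the linearized flow, $0$ is an isolated eigenvalue. Its generalized eigenspace has dimension four and is spanned by the infinitesimal symmetries.

If $\ddot X=-\omega^2X$, a direct computation shows that the transformation
\begin{equation}\label{eq:kohn}
\mathcal K_Xu(t,x):=e^{i(\dot Xx/2-X\dot X/4)}u(t,x-X(t))
\end{equation}
preserves the equation $iu_t+\Delta u=(V*|u|^2+\omega^2x^2/4)u$.

Finally, we recall a standard consequence of subharmonicity.

\begin{lemma}\label{L:small}
Let $f_1,\dots,f_r$ be holomorphic on $\{|z_i|\le4\}\subset\mathbb C^n$ and bounded by $e^{C_0H}$. Suppose that each $|f_j|$ is at least $e^{-C_0H}$ at some point of $\{|z_i|\le2\}$. Let $I\subset[-2,2]^n$ be a box with non-empty interior. Then, at some point of $I$, all of the $|f_j|$ are at least $e^{-CH}$, where $C=C(C_0,r,I)$.
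\end{lemma}

\begin{proof}
By the Poisson inequality, the mean of $\log|f_j|$ over the torus $|z_i|=3$ is at least $-CH$. Hence $|f_1\cdots f_r|\geq e^{-CH}$ at some point of this torus. The two-constants theorem in a slit disc, applied to one variable at a time, gives such a bound at a point of $I$. It passes to each factor, since the other factors are bounded from above.
\end{proof}

\section{Reduction to an approximate solution.}

\subsection{Systems, the closing lemma and the converter:}
By a \emph{system} we mean finitely many equations
\begin{equation}\label{eq:sys}
i\partial_tu_j+\Delta u_j=\Big(V*|u_j|^2+\sum_{k\neq j}U_{jk}*|u_k|^2\Big)u_j,
\end{equation}
where $V\in\mathcal V_0$, and the \emph{couplings} $U_{jk}=\check U_{kj}\in W^{\infty,1}$ are real.

\begin{lemma}\label{L:scalar}
Let $(u_0,\dots,u_J)$ be an $L^2$ solution of \eqref{eq:sys} on $[0,T]$, and put $x_j=\ell(2^j-1)$. There are $V_\ell\in\mathcal V_0$ with $\|V_\ell-V\|_{W^{n,1}}\lesssim_n\sum\|U_{jk}\|_{W^{n,1}}$ such that the solution $u^\ell$ of \eqref{eq:H} with potential $V_\ell$ and data $\sum u_j(0,\cdot-x_j)$ satisfies
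$$\liminf_{\ell\to\infty}\|P_{>K}u^\ell(T)\|_{L^2}\geq\|P_{>K}u_1(T)\|_{L^2}\qquad\text{for every }K.$$
\end{lemma}

\begin{proof}
We add a zero component, coupled to $u_0$ by a multiple of $g$, so that $\sum\int U_{jk}=0$. Let
$$V_\ell:=V+\sum_{j\neq k}U_{jk}(\cdot-x_j+x_k).$$
The numbers $2^j-2^k$, $j\neq k$, are distinct. If we insert $\sum u_j(t,\cdot-x_j)$ into \eqref{eq:H}, every term which does not appear in \eqref{eq:sys} therefore contains factors whose centers separate as $\ell\to\infty$. By dominated convergence, the error tends to zero in $L^1_tL^2_x$. Hence $u^\ell(T)-\sum u_j(T,\cdot-x_j)\to0$ in $L^2$. The translates are asymptotically orthogonal, and the claim follows.
\end{proof}

We call $(u_1,\dots,u_4)$ a \emph{$p$-approximate solution} on $[0,T]$ if $\|u_j\|_{L^\infty_tH^1_x}\le T$ and \eqref{eq:sys} holds up to an error of norm at most $T^{-p}$ in $L^\infty_tL^2_x$.

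\begin{proposition}[Closing lemma]\label{P:close}
For each $n$ there is $p$ such that the following holds for all large $T$. Let $(u_1,\dots,u_4)$ be a $p$-approximate solution of a system whose potentials have $W^{n+10,1}$ norm at most $T$. Then one can add finitely many components so that the enlarged system has an exact solution with these properties:
\begin{enumerate}
\item Its first four components equal the $u_j$ at $t=0$, and are within $T^{-1}$ of them in $L^\infty_tL^2_x$.
\item The new initial data are Schwartz functions, and their $H^n$ norms add up to at most $T^{-1}$.
\item The $W^{n,1}$ norms of the new couplings add up to at most $T^{-1}$.
\end{enumerate}
\end{proposition}

\begin{proposition}[The converter]\label{P:conv}
There is $V_b\in\mathcal V_0$ with the following property. Let $V_0\in\mathcal G$ satisfy $\|V_0\|_{L^1}\le M$, and let $\widehat{V_0}$ vanish on $[-B_M,B_M]$, where $B_M$ is large in terms of $M$. Fix $p\in\mathbb N$ and $\delta\in(0,1)$. Next, fix $\Omega_1$ sufficiently large, then $\Omega_2$ sufficiently large, and then any $\mu\in(0,1)$.

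For all large $N$, there is a system with a $p$-approximate solution on an interval $[0,T]$, where $N\le T\le\exp(N^{207})$. With $\Omega_3:=N^2$, it satisfies the following as $N\to\infty$.
\begin{enumerate}
\item[(a)] In $W^{\infty,1}$, we have $U_{jk}=o(1)$ and $V=V_b+z_0V_0+o(1)$, for some $z_0=z_0(N)\in[1-\delta,1]$.
\item[(b)] We have $u_2=\check u_1$. Modulo functions of size $O_{n,M}(1)$ in each $H^n$,
$$u_1(0)=\varphi_2,\qquad u_1(T)=\varphi_1+\varphi_3,\qquad u_3=u_4=0\ \text{ at }t=0,T.$$
Here $\widehat{\varphi_j}$ is supported in $\{\Omega_j-2\le\xi^2\le\Omega_j\}$, and
$$\|\varphi_1\|_{L^2}^2\to\mu,\qquad\|\varphi_2\|_{L^2}^2\to\mu,\qquad N^2\|\varphi_3\|_{L^2}^2\to\mu(\Omega_2-\Omega_1).$$
\end{enumerate}
\end{proposition}

\subsection{Proof of Theorems \ref{T1}, \ref{T2} and \ref{T3}:}

\begin{proof}[Proof of Theorem \ref{T1}, assuming Propositions \ref{P:close} and \ref{P:conv}]
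Let $\mathcal U_k$ be the set of pairs $(V,\Phi)$ for which there are $t>0$ and $K>k$ with
$$\log t<K^{210},\qquad\|P_{>K}u(t)\|_{L^2}>K^{-1-1/k}.$$
This set is open. If a pair lies in every $\mathcal U_k$, then $\|u(t_k)\|_{H^s}\geq K_k^{s-1-1/k}$. This forces $t_k\to\infty$ and gives \eqref{eq:growth}. By the theorems of Baire and Kuratowski--Ulam, it suffices to show that $\mathcal U_k$ is dense in $\mathcal V_0\times H^\infty$.

Fix $(V^\circ,\Phi^\circ)$, $n$ and $\delta$. We may assume that $V^\circ\in\mathcal G$ and that $\widehat{V^\circ}$ vanishes near $0$. The rescaling
\begin{equation}\label{eq:scale}
u_j\mapsto\alpha^{-1/2}\kappa\,u_j(\kappa^2t,\kappa x),\qquad(V,U_{jk})\mapsto\alpha\kappa\,(V,U_{jk})(\kappa x)
\end{equation}
preserves \eqref{eq:sys}. For $\kappa\le1$, it multiplies $W^{n,1}$ norms of potentials by at most $\alpha$, and $H^n$ norms of data by at most $(\kappa/\alpha)^{1/2}$.

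Take $\alpha=\delta$, and let $V_0$ be the potential which \eqref{eq:scale} maps to $V^\circ$. Then $M=\|V^\circ\|_{L^1}/\alpha$ does not depend on $\kappa$. For small $\kappa$, Proposition \ref{P:conv} applies to $V_0$. We use it with $p=p(n)$ from Proposition \ref{P:close} and with $\mu=\Omega_2^{-n}$. The initial data then have size $O_{n,M}(1)$ in $H^n$.

We apply Proposition \ref{P:close}, rescale by \eqref{eq:scale}, add an uncoupled component $u_0$ with data $\Phi^\circ$, and apply Lemma \ref{L:scalar}. For large $N$ and $\ell$, this gives a pair $(V,\Phi)$ with
$$\|V-V^\circ\|_{W^{n,1}}\le C(n,V^\circ)\delta,\qquad\|\Phi-\Phi^\circ\|_{H^n}\le C(n,M)(\kappa/\alpha)^{1/2},$$
whose solution satisfies
$$\|P_{>\kappa N/2}\,u(\kappa^{-2}T)\|_{L^2}\geq cN^{-1}.$$
Here $c>0$ does not depend on $N$. Since $\log T\le N^{207}$, the pair lies in $\mathcal U_k$ for large $N$. Choosing $\delta$ small and then $\kappa$ small proves density.
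\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
For $k\geq2$, the pairs with $\sup_{t>0}\|u(t)\|_{H^{1/k}}>k$ form an open set, because this norm is lower semicontinuous on $L^2$. To prove density, we repeat the previous argument with $\mu=\Omega_1^{-1}$ and with the reversed approximate solution $\overline{u_j(T-t)}$.

For $s<1$, we have $\|\varphi_1\|_{H^s}\lesssim1$ and $\|\varphi_3\|_{H^s}\to0$. Hence the perturbation of the data is again $O_{n,M}((\kappa/\alpha)^{1/2})$ in $H^s$. At the final time, a mass $\gtrsim\kappa/(\alpha\Omega_1)$ lies at frequencies above $\kappa\sqrt{\Omega_2}/2$. It remains to take $\Omega_2$ large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
The set $\mathcal U_k$ is also open in $\mathcal V_+\times H^\infty$. Any $V^\circ\in\mathcal V_+$ is a $C^n$ limit of elements of $\mathcal V_0$: cut it off and subtract a wide, shallow bump. Hence there is a pair $(V,\Phi)\in\mathcal U_k$ with $V\in\mathcal V_0$, which is $\delta$-close to a given $(V^\circ,\Phi^\circ)$ in $C^n\times H^n$. In particular, $V\geq-\delta$.

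Let $\chi\geq0$ be an even test function which equals $1$ near $0$. Then $(V+\delta)\chi(\cdot/\ell)\in\mathcal V_+$ is $O(\delta)$-close to $V^\circ$ for large $\ell$. Adding a constant to $V$ only changes the phase of $u$. By dominated convergence and Gronwall's inequality, the new pair therefore lies in $\mathcal U_k$ for large $\ell$.
\end{proof}

\subsection{Proof of the closing lemma:}

\begin{proof}[Proof of Proposition \ref{P:close}]
Put $r=T^{-p}$. In this proof, constants $C$ depend on $n$ but not on $p$.

\textbf{Step 1: The missing potential.} Let $\mathcal N_j(u)$ be the potential in parentheses in \eqref{eq:sys}, and let $W^0=\mathcal N(u)$. Let $\mathcal B$ be the closed ball of radius $r$ about $W^0$ in the real space $C([0,T];C^1_b)^4$. For $W\in\mathcal B$, let $u_j[W]$ solve the linear Schr\"odinger equation with potential $W_j$ and data $u_j(0)$.

The $H^1$ norm of $u[W]$ is at most $T^C$. By unitarity, $\|u[W]-u\|_{L^\infty_tL^2_x}\le T^Cr$, and $W\mapsto u[W]$ is $T^C$-Lipschitz in this norm. We define
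$$E[W]:=W^0-\mathcal N(u[W]).$$
Let $Y$ be the space of Lipschitz maps $[0,T]\to W^{n+6,1}$. We claim that
\begin{equation}\label{eq:E}
\|E[W]\|_Y\le T^Cr,\qquad\|E[W]-E[W']\|_Y\le T^C\|W-W'\|.
\end{equation}
Only the time derivative needs an argument. We use \eqref{eq:cont} and the identity
$$\mathsf j(f+h)-\mathsf j(f)=2\im\big(\bar h(f+h)_x-\bar f_xh+(\bar fh)_x\big).$$
The outer derivatives fall on the convolution kernel, so the difference $h$ is needed only in $L^2$. This proves \eqref{eq:E}. By a bounded linear operation, we extend $E$ to a Lipschitz function of $t\in\R$ supported in $[-1,T+1]$.

\textbf{Step 2: Synthesis by free waves.} Let $\varepsilon\in(0,1)$ and $t_l=l\varepsilon^2\in[-1,T+1]$. Let $\phi^0_l$ be the free Gaussian wave of mass $\sqrt r$ for which
$$\widehat{|\phi_l^0|^2}(t,\xi)=\sqrt r\,\exp\Big(-\frac{\xi^2}2\big(\varepsilon^2+\varepsilon^{-2}(t-t_l)^2\big)\Big).$$
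We put
$$U_{j,l}:=\frac{\varepsilon}{\sqrt{2\pi r}}\,|D|E_j(t_l),\qquad O_j:=\sum_lU_{j,l}*|\phi_l^0|^2.$$
The operator $|D|$ maps $W^{2,1}$ to $L^1$, so $U_{j,l}\in W^{\infty,1}$.

Apart from the factor $e^{-\varepsilon^2\xi^2/2}$, the function $\widehat{O_j}(t,\xi)$ is a Riemann sum of mesh $\varepsilon^2$. It approximates the convolution in time of $\widehat{E_j}(\cdot,\xi)$ with the normalized Gaussian of width $\varepsilon/|\xi|$. The error of a Riemann sum is at most the mesh times the total variation. Therefore
$$|\widehat{O_j}-\widehat{E_j}|\lesssim\langle\xi\rangle^{-6}\big(\min(1,\varepsilon/|\xi|)+\varepsilon\langle\xi\rangle\big)\|E\|_Y,$$
and so $\|O-E\|_{C_tC^1_x}\lesssim\sqrt\varepsilon\,\|E\|_Y$. By \eqref{eq:E}, we can fix $\varepsilon=T^{-C}$ so that $W\mapsto O-E$ has size at most $r/4$ and Lipschitz constant at most $1/4$.

\textbf{Step 3: The fixed point.} Let $\phi_{j,l}$ solve
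$$i\phi_t+\Delta\phi=\big(V*|\phi|^2+\check U_{j,l}*|u_j[W]|^2\big)\phi,\qquad\phi(0)=\phi_l^0(0).$$
There are at most $T^C$ indices $l$. In $W^{n+4,1}$, the coupling $U_{j,l}$ has size at most $T^Cr^{1/2}$ and Lipschitz constant at most $T^Cr^{-1/2}$. The potential in the last equation is thus at most $T^Cr^{1/2}$. It follows that $|\phi_{j,l}|^2-|\phi_l^0|^2$ has size at most $T^Cr$ in $L^\infty_tL^1_x$, and Lipschitz constant at most $T^C$. Hence
$$O'_j:=\sum_lU_{j,l}*\big(|\phi_{j,l}|^2-|\phi_l^0|^2\big)$$
has size at most $T^Cr^{3/2}$ and Lipschitz constant at most $T^Cr^{1/2}$.

For large $p$, the map $W\mapsto W^0+(O-E)+O'$ is a contraction of $\mathcal B$. At its fixed point,
$$W_j=\mathcal N_j(u[W])+\sum_lU_{j,l}*|\phi_{j,l}|^2.$$
So $(u_j[W],\phi_{j,l})$ is an exact solution of an enlarged system. The new data have total $H^n$ norm at most $T^Cr^{1/4}$. All three claims follow when $p$ is large.
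\end{proof}

\section{The trapped soliton and its radiation.}

The rest of the paper proves Proposition \ref{P:conv}. From now on, constants may depend on all of its parameters except $N$.

\subsection{Scales and potentials:}
Let $\Lambda=N^{200}$. We fix the scales
\begin{gather*}
H=\Lambda^{1.02},\qquad\beta=\exp(-\Lambda^{1.03}),\qquad L=\lfloor\Lambda^{1.04}\rfloor,\\
R=\Lambda^{1.05},\qquad S=\Lambda^{1.1},\qquad A=\Lambda^{1.7},\\
\sigma=\Lambda^{1.8},\qquad t_*=\Lambda^{2.05},\qquad\eta=\Lambda^{-0.7}.
\end{gather*}
A quantity is \emph{moderate} if it is $O(e^{CH})$, and \emph{negligible} if it is $O(e^{-cL})$ for some $c>0$. We write $\OO(\beta^n)$ for $\beta^n$ times a moderate quantity. We write $\equiv$ for equality up to a negligible error. A negligible quantity stays negligible when multiplied by $e^{CH}$ or by $\beta^{-C}$. By \eqref{eq:gev}, a fixed element of $\mathcal G$ is negligible at distance $R$.

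The soliton will have speed $v\approx\Lambda^{-1}$. The trap is $\zeta q$, where $|\zeta|\le4\Lambda^{-5.2}$ and
$$q(x):=\frac{x^2}{4\sqrt\pi\,S}\int_{-3A}^{3A}e^{-(x-x')^2/S^2}\,dx'.$$
In the strip $|\im x|\le2S$, we have $|q|\lesssim A^2$. Moreover $q\equiv x^2/4$ for $|\re x|\le2A$, and $q\equiv0$ for $|\re x|\geq4A$. Note that $|\zeta|A^3\lesssim\Lambda^{-0.1}$, so $\zeta q\to0$ in $W^{\infty,1}$.

Let $d=3p+3$. A \emph{carrier} is a number $\sum_{j=1}^3n_j\Omega_j$ with integers $|n_j|\le4^{d+1}$. For $\tau$ near a positive carrier, we put $k(\tau)=\sqrt{\tau-1}$. The one exception is the carrier $\Omega_2$, near which $k(\tau)=-\sqrt{\tau-1}$. This sign makes the waves at $\Omega_2$ incoming.

With a large absolute constant $B$, we define
$$\widehat{V_b}(\xi)=\widehat g(B\xi)-\widehat g(\xi/B)\le0,\qquad K_j=\frac{\Lambda\Omega_j}2,\qquad K_j'=K_j+k(\Omega_j),$$
$$V_j(x)=2e^{-\Lambda}g(x)\cos(K_j'x)\quad(j=1,2,3),\qquad V=V_b+\sum_{j=0}^3z_jV_j,\quad|z_j|\le4.$$
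For now, $z$ and $\zeta$ are complex. We will also use couplings
$$G_j(x)=2g(x)\cos(\xi_jx),\qquad\xi_j=K_j+O(\sqrt{\Omega_j}).$$

Suppose that two positive carriers have the same leading term $n_j\Omega_j$. Then their values of $|k|$ differ by $O_d(\Omega_{j-1}\Omega_j^{-1/2})$, where $\Omega_0:=0$. Otherwise the values differ by $\gtrsim_d\sqrt{\Omega_1}$, and they are always $O(N)$. The Fourier transforms of $V_b$ and $V_0$ are supported in a fixed compact subset of $\R\setminus\{0\}$. Those of $V_j$ and $G_j$, $j\geq1$, are supported in $|\xi|\geq\Lambda$. The order in which the $\Omega_j$ are chosen therefore gives, for all positive carriers $\tau,\tau'$:
\begin{equation}\label{eq:hole}
\begin{gathered}
\widehat V\text{ and the }\widehat{G_j}\text{ vanish within a fixed distance of }\pm k(\tau)\pm k(\tau'),\\
|k(\tau)-k(\tau')|\gtrsim N^{-1}\quad\text{if }\tau\neq\tau'.
\end{gathered}
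\end{equation}

\subsection{The soliton and the linearized operator:}
If $B$, $B_M$ and $N$ are large, then $\|\langle\xi\rangle^{-1}(\widehat V+1)\|_{L^2}$ is small. So $f\mapsto V*f+f$ has small norm from $H^1$ to $L^\infty$. We apply the implicit function theorem at $Q_*$, in the space of even functions $f$ with $e^{\langle y\rangle/2}f\in H^2$. For $\lambda$ near $1$, it gives a solution of
$$-Q_\lambda''+\lambda Q_\lambda+(V*Q_\lambda^2+\zeta q)Q_\lambda=0.$$
This solution is holomorphic in $(\lambda,z,\zeta)$ and real for real parameters. Its mass has non-zero derivative in $\lambda$. By the equation, its derivatives of order $n$ are $O_{n,M}(e^{-|y|/2})$. We put $Q=Q_1$ and $m=\int Q^2$.

Let $\mathbf 1=(1,1)$ and $\mathcal J=\operatorname{diag}(1,-1)$. On pairs $\vec w=(w_1,w_2)$, we define
\begin{gather*}
\mathcal H_0=-\Delta+1+\zeta q,\qquad\mathcal M\vec w=(V*Q^2)\vec w+Q\,\big(V*(Q(w_1+w_2))\big)\mathbf 1,\\
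\mathcal A(\tau)=\mathcal H_0+\mathcal M-\tau\mathcal J.
\end{gather*}
We use the bilinear pairing $\langle\vec w,\vec F\rangle=\int(w_1F_1+w_2F_2)$, for which these operators are symmetric.

\begin{lemma}\label{L:res}
Let $\tau$ be within $\eta$ of a positive carrier, and let $k=k(\tau)$. The equation $\mathcal H_0f=\tau f$ has a holomorphic solution $f_\tau=e^{iky}(1+o(1))$ on the rectangle
$$\mathcal D:=\{|\re y|\le2A,\ |\im y|\le S\}.$$
On $[-A,A]$, the operator $\mathcal A(\tau)$ has a right inverse $\mathcal R(\tau)$ of moderate norm in $L^\infty$. Suppose that $\vec F$ is moderate, and negligible for $|y|\geq CR$, where $C\geq1$. Then
\begin{equation}\label{eq:far}
\mathcal R(\tau)\vec F\equiv-\mathsf w^{-1}\langle\psi_\tau(\pm\,\cdot),\vec F\rangle\,\big(f_\tau(\pm y),0\big)\qquad\text{for }\pm y\geq(C+1)R.
\end{equation}
Here $\mathsf w=2ik(1+o(1))$ and $\psi_\tau=(\check f_\tau,0)+O(|k|^{-1}e^{\eta|y|})$. All of these objects are holomorphic in $(\tau,z,\zeta)$.
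\end{lemma}

\begin{proof}
Let $y_*=2iS\sgn\re k$. We write $f_\tau=e^{iky}a$ and solve
$$a(y)=1+\int_y^{y_*}\frac{e^{2ik(y'-y)}-1}{2ik}\,\zeta q(y')a(y')\,dy'$$
along straight segments. We have $|\im k|\le\eta$ and $\eta A\ll S$, so the exponential has modulus at most $1$. Iteration gives $|a-1|+|a'|\lesssim|\zeta|A^3$.

Let $\mathsf w=2f_\tau(0)f_\tau'(0)$. Let $\mathcal R_0$ act on the first component by the kernel
$$-\mathsf w^{-1}f_\tau(\max(y,y'))\,\check f_\tau(\min(y,y')),$$
and on the second by $(\mathcal H_0+\tau)^{-1}$. The kernel of the latter is $O(|k|^{-1}e^{-|y-y'|})$. Then $\mathcal R_0$ is a symmetric right inverse of $\mathcal H_0-\tau\mathcal J$. It maps $e^{-\eta|y|}L^1$ to $e^{\eta|y|}L^\infty$ with norm $O(|k|^{-1})$.

By \eqref{eq:gev}, the operator $\mathcal M$ on $[-A,A]$ maps $e^{\eta|y|}L^\infty$ to $e^{-\eta|y|}L^1$, with a bound which depends only on $V_0$. For large $\Omega_1$, we can therefore define
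$$\mathcal R=(1+\mathcal R_0\mathcal M)^{-1}\mathcal R_0,\qquad\psi_\tau=(1+\mathcal R_0\mathcal M)^{-1}(\check f_\tau,0).$$
We have $\mathcal R\vec F=\mathcal R_0\vec F'$, where $\vec F'=\vec F-\mathcal M\mathcal R\vec F=(1+\mathcal M\mathcal R_0)^{-1}\vec F$. The function $\vec F'$ is negligible for $|y|\geq CR$. The formula for the kernel and the symmetry now give \eqref{eq:far}.
\end{proof}

\subsection{The emission amplitudes:}
Let $\omega^2=\zeta$ and $X(t)=v\omega^{-1}\sin\omega t$. With $\varrho_\tau:=Q(\psi_{\tau,1}+\psi_{\tau,2})$, we define, for $|\tau-\Omega_j|\le\eta$,
$$\Gamma_j^\pm(\tau):=\int_{|t|\le100t_*}\int_{|y|\le A}e^{i\tau t}\,(G_j*Q^2)(y+2X(t))\,\varrho_\tau(\pm y)\,dy\,dt.$$

\begin{proposition}[Lower bound on the emission]\label{P:emit}
One can choose the $\xi_j$ and real parameters
$$z_0\in[1-\delta,1],\quad z_1,z_2,z_3\in[0,1],\quad|v-\Lambda^{-1}|\le\Lambda^{-1.9},\quad\zeta\in[\Lambda^{-5.2},2\Lambda^{-5.2}]$$
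so that $\max_\pm|\Gamma_j^\pm(2v\xi_j)|\geq e^{-CH}$ for $j=1,2,3$.
\end{proposition}

We prove this in Appendix A, and we fix these parameters in Section 5. Note that
\begin{equation}\label{eq:tune}
|2v\xi_j-\Omega_j|\lesssim\Lambda^{-0.89}\ll\eta,\qquad v/\omega\sim\Lambda^{1.6}\ll A,\qquad vt_*\sim R,\qquad Nt_*\ll\omega^{-1}.
\end{equation}

\section{Construction of the converter.}

\subsection{The system and the classes of functions:}
We put
$$G=\sum_{j=1}^3\beta_jG_j,\qquad U=\frac{\zeta q}m.$$
Here $\beta_3=\beta$, and $\beta_1,\beta_2=\OO(\beta)$ will be chosen later. The couplings are $U_{12}=G$, $U_{34}=0$, and $U_{jk}=U/2$ for $j\le2<k$. This gives part (a) of Proposition \ref{P:conv}.

We take $u_1=u$, $u_2=\check u$, and $u_3=u_4=b$ with $b$ even. The system becomes
\begin{align}
iu_t+\Delta u&=\big(V*|u|^2+G*|\check u|^2+W\big)u,&W&=U*|b|^2,\label{eq:u}\\
ib_t+\Delta b&=\big(V*|b|^2+\Psi\big)b,&\Psi&=\tfrac12U*\big(|u|^2+|\check u|^2\big).\label{eq:b}
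\end{align}

We first describe one crossing, which takes place near $t=0$. We use the following terms.
\begin{itemize}
\item A function is \emph{slow} if it is holomorphic and moderate for $|\re t|\le100t_*$, $|\im t|\le\sigma$, uniformly in the space variable.
\item A \emph{pulse} is a slow function which is negligible for $|\re t|\geq10t_*$.
\item A \emph{signal} is a sum $\sum_\tau e^{-i\tau t}F_\tau(t,y)$ over the carriers, where $|y|\le A$ and the $F_\tau$ are pulses. Bounds on a signal always refer to the amplitudes $F_\tau$.
\item A signal is \emph{localized} if it is negligible for $|y|\geq CR$, for some constant $C$.
\item A signal is \emph{radiating} if, for $\pm y\geq CR$ and up to a negligible error, it has the form
\begin{equation}\label{eq:rad}
\sum_{\tau>0}e^{-i\tau t\pm ik(\tau)y}\,a_\tau^\pm(t,y).
\end{equation}
Here the $a_\tau^\pm$ are pulses which are holomorphic in $y\in\mathcal D$. We also require that each term solve $iw_t=\mathcal H_0w$ on $\mathcal D$, up to an error with negligible amplitude.
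\end{itemize}
We will apply Cauchy's estimate in $t$ a bounded number of times. Each application moves the boundaries of the above time regions by a small fraction of $\sigma$. Since $\sigma\ll t_*$, we do not record these changes.

\subsection{The solution near the soliton:}
Suppose for now that $W=\zeta x^2/4+c(t)$. We substitute
\begin{equation}\label{eq:ansatz}
u=e^{-i\int_0^tc}\,\mathcal K_X\big(e^{it}(Q+Z)\big).
\end{equation}
Up to a negligible error, \eqref{eq:u} becomes
\begin{equation}\label{eq:Z}
\mathcal LZ=\mathcal N(Z)+\Theta[Z]\,(Q+Z),
\end{equation}
where
\begin{align*}
\mathcal LZ&=iZ_t-\mathcal H_0Z-(V*Q^2)Z-Q\,V*(Q(Z+Z^*)),\\
\mathcal N(Z)&=(Q+Z)\,V*(ZZ^*)+Z\,V*(Q(Z+Z^*)),\\
\Theta[Z](t,y)&=\int G(y+y'+2X(t))\,\big((Q+Z)(Q+Z)^*\big)(t,y')\,dy'.
\end{align*}
In the complex time region, we have $|\im X|\lesssim\Lambda^{0.8}$. By \eqref{eq:tune},
$$|\im(2\xi_jX-\Omega_jt)|\lesssim\Lambda^{-0.89}\sigma+N^2\zeta t_*^2\sigma\ll H.$$
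Hence $G_j(y+2X(t))$ is a sum of two terms $e^{\pm i\Omega_jt}$ times a slow function. By \eqref{eq:gev}, it is negligible when $|y+2\re X|\geq R$.

The solitons near $Q$ are
$$\Sigma_\vartheta=e^{-it}\mathcal K_Y\big(e^{i(\lambda t+\gamma)}Q_\lambda\big),\qquad\ddot Y=-\zeta Y,\qquad\vartheta=(\lambda-1,\gamma,Y(0),\dot Y(0)).$$
Their derivatives in $\vartheta$ at $0$ are
\begin{gather*}
e_1=\partial_\lambda Q+itQ,\qquad e_2=iQ,\\
e_3=-\cos(\omega t)\,Q'-\tfrac i2\omega\sin(\omega t)\,yQ,\qquad e_4=-\omega^{-1}\sin(\omega t)\,Q'+\tfrac i2\cos(\omega t)\,yQ.
\end{gather*}
They satisfy $\mathcal Le_l\equiv0$. We will switch from $Q$ to $\Sigma_\vartheta$ with the step function $\chi(t)=\frac12(1+\operatorname{erf}(\Lambda^{-1.4}t))$. It is slow, and $\chi'$ is a pulse.

\begin{lemma}\label{L:lin}
For each localized signal $F$, there are a radiating signal $w$ and $\vartheta\in\R^4$ such that
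$$\mathcal Lw+i\chi'\sum_l\vartheta_le_l\equiv F\qquad\text{for }|y|\le A.$$
The map $F\mapsto(w,\vartheta)$ is real-linear and has moderate norm.
\end{lemma}

\begin{proof}
For a carrier $\tau\geq0$, let $\vec F=(F_\tau,F_{-\tau}^*)$ and $\vec w=(w_\tau,w_{-\tau}^*)$. The equation $\mathcal Lw=F$ reads
$$\big(\mathcal A(\tau)-i\mathcal J\partial_t\big)\vec w=-\vec F.$$

\textbf{Case 1: $\tau>0$.} We expand $\mathcal R(\tau+\nu)=\sum\mathcal R_n\nu^n$ and set
\begin{equation}\label{eq:taylor}
\vec w=-\sum_{n\le L}\mathcal R_n(i\partial_t)^n\vec F.
\end{equation}
The sum telescopes in the equation, and leaves the error $\mathcal J\mathcal R_L(i\partial_t)^{L+1}\vec F$. By Cauchy's estimate, $\|\mathcal R_n\|\le e^{CH}\eta^{-n}$, while $\partial_t^n$ costs a factor $(Cn/\sigma)^n$. Since $L\ll\eta\sigma$, the terms decay geometrically. So $\vec w$ is a pulse and the error is negligible.

We have $f_{\tau+\nu}(y)=e^{ik(\tau)y}\,O(e^{C\eta A})$ on $\mathcal D$, and $\eta A\le H$. The same estimates therefore apply to the right-hand side of \eqref{eq:far} for complex $y$. This shows that $w$ is radiating.

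\textbf{Case 2: $\tau=0$.} As an operator from $H^1(\R)$ to $L^2(\R)$, the difference between $\mathcal J\mathcal A(0)$ and the linearized operator of the cubic NLS is small. Hence the spectrum of $\mathcal J\mathcal A(0)$ in a fixed disc about $0$ has a Riesz projection $\Pi$ of rank four, which is close to that of the cubic NLS.

The span of the vectors $\vec e_l=(e_l,e_l^*)$ does not depend on $t$. Up to negligible errors, it is invariant under $\mathcal J\mathcal A(0)$, with eigenvalues $0,0,\pm\omega$. So it agrees with the range of $\Pi$ up to a negligible error.

We use \eqref{eq:taylor} with $\mathcal R(\nu)=(\mathcal J\mathcal A(0)-\nu)^{-1}(1-\Pi)\mathcal J$. This solves the equation for the source $\vec F-\mathcal J\Pi\mathcal J\vec F$. The solution is localized, because
$$\mathcal R(\nu)\vec F=(\mathcal H_0-\nu\mathcal J)^{-1}\big(\vec F-\mathcal J\Pi\mathcal J\vec F-\mathcal M\mathcal R(\nu)\vec F\big),$$
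and the first operator on the right has an exponentially decaying kernel.

For the remaining part, we write $\Pi\mathcal J\vec F\equiv i\sum\alpha_l'(t)\vec e_l$, where $\alpha_l$ vanishes at the left end of the time interval. The $\alpha_l'$ are pulses, and they are real for real $t$. Let $\vartheta_l$ be the value of $\alpha_l$ at the right end. Adding the localized pulse $\sum(\alpha_l-\chi\vartheta_l)e_l$ to $w$ completes the proof.
\end{proof}

The next lemma says that radiation does not interact with itself.

\begin{lemma}\label{L:hole}
Let $\mathcal C$ be a kernel with $|\mathcal C(y)|\le e^{CH}\exp(-|y|^{0.999})$, whose Fourier transform vanishes near $\xi\in\R$. Let $a$ be moderate on $\R$, and holomorphic and moderate for $|y-y_0|\le S/4$. Then $(\mathcal C*(e^{i\xi\,\cdot}a))(y_0)\equiv0$.
\end{lemma}

\begin{proof}
The convolution vanishes when $a$ is a polynomial. So we may subtract from $a$ its Taylor polynomial of degree $L$ at $y_0$. For $|y-y_0|\le R$, the remainder is at most $e^{CH}(CR/S)^L$. Elsewhere it is at most $e^{CH}(1+4|y-y_0|/S)^L$. Since $L\ll R^{0.999}$, the decay of $\mathcal C$ makes the contribution of this region negligible.
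\end{proof}

We now solve \eqref{eq:Z}. Let $D_\vartheta$ be the Taylor polynomial of degree $d$ of $\Sigma_\vartheta-Q$ in $\vartheta$. Its coefficients are slow, and they are negligible for $|y|\geq R$. If $\vartheta=\OO(\beta)$, then $\mathcal LD_\vartheta=\mathcal N(D_\vartheta)+\OO(\beta^d)$ for real $t$. We put
$$Z=\chi D_\vartheta+w.$$
Up to $\OO(\beta^d)$, \eqref{eq:Z} becomes the equation of Lemma \ref{L:lin} with
$$F=\mathcal N(Z)-\chi\mathcal N(D_\vartheta)-i\chi'\Big(D_\vartheta-\sum_l\vartheta_le_l\Big)+\Theta[Z](Q+Z).$$
In this formula, we extend $w$ by zero and restrict $F$ to $|y|\le A/2$.

If $w$ is radiating, then $F$ is a localized signal. To see this, first let $|\re t|\geq10t_*$. Then $w$ and $\chi(1-\chi)$ are negligible. Also $|\re X|\geq5R$, so the last term of $F$ is negligible. Next, let $|y|\geq CR$ with $C$ large. Then each convolution only sees products of the waves \eqref{eq:rad} with their conjugates. By \eqref{eq:hole} and Lemma \ref{L:hole}, it is negligible.

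Starting from $(w,\vartheta)=0$, we apply Lemma \ref{L:lin} to this $F$, and repeat $d$ times. The map $(w,\vartheta)\mapsto F$ is polynomial. Each of its terms is at least quadratic or carries a factor $\beta_j$. So each step multiplies the difference of successive iterates by $\OO(\beta)$. All time frequencies which arise are carriers.

We obtain a solution of \eqref{eq:Z} on $|y|\le A/2$ with error $\OO(\beta^d)$. It depends continuously on $(\beta_1,\beta_2)$, and
\begin{equation}\label{eq:first}
w=\sum_j\beta_jw^{(j)}+\OO(\beta^2),\qquad\vartheta=\OO(\beta^2).
\end{equation}
Here $w^{(j)}$ corresponds to the source $(G_j*Q^2)(y+2X)\,Q$, whose only carriers are $\pm\Omega_j$.

\subsection{The radiation leaves the trap:}
We call $\rho(t,x)$ \emph{admissible} if it is slow, even in $x$, real for real $t$, supported in $|x|\le CR$, and
$$\int\rho\,dx=m,\qquad\rho=Q^2+\OO(\beta).$$
In this subsection, we solve \eqref{eq:u} with the prescribed potential $W=U*\rho$. For $|\im x|\le S$, this potential is $O(\zeta A^2)$. It satisfies $W\equiv\zeta x^2/4+c(t)$ for $|\re x|\le A$, where $c=\frac\zeta{4m}\int x^2\rho$. It is negligible for $|\re x|\geq5A$.

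\textbf{Step 1: Continuation through the trap.} Under \eqref{eq:ansatz}, each term of \eqref{eq:rad} becomes a wave $e^{ikx-ik^2t}a(t,x)$ with $k=\pm k(\tau)$. We have $|\im X|\ll S$ and $N|\im X|\ll H$. So $a$ is a pulse, holomorphic for $|\re x|\le A$, $|\im x|\le S/2$. There it solves
\begin{equation}\label{eq:amp}
a_{xx}+2ika_x=(W-i\partial_t)a
\end{equation}
up to a negligible error.

We replace $a$ by the exact solution of \eqref{eq:amp} on $|\re x|\le20A$, $|\im x|\le S/2$, which has the same Cauchy data at $x_*=\frac i2S\sgn k$. It is defined by
$$a(x)=a(x_*)+a_x(x_*)\frac{1-e^{2ik(x_*-x)}}{2ik}+\int_x^{x_*}\frac{e^{2ik(x'-x)}-1}{2ik}\,(W-i\partial_t)a(x')\,dx'.$$
The exponentials are bounded along straight segments. By Cauchy's estimate in $t$, the $n$-th term of the Neumann series is bounded by the size of the data times
$$\frac{(CA)^n}{n!}\Big(C\zeta A^2+\frac{Cn}\sigma\Big)^n\le2^{-n}.$$
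Only the data within a small fraction of $\sigma$ of the time $t$ enter this bound. Hence the new $a$ is a pulse. Applied to differences, the same estimate shows that it agrees with the old one for $|\re x|\le A$, up to a negligible error. It also shows that $a$ is Lipschitz in $\rho$, with constant $\OO(\beta)$.

\textbf{Step 2: Passage to free waves.} We treat the side $x>0$; the other is symmetric. Let $h(\nu,x)=e^{ikx}\int e^{i\nu t}a(t,x)\,dt$, where $a$ has been cut off smoothly at times when it is negligible. Shifting the contour in $t$ shows that the frequencies $|\nu|\geq\eta$ give a negligible contribution.

For $|\nu|\le2\eta$, let $k_\nu=\sgn(k)\sqrt{k^2+\nu}$. For $\re x\geq5A$, the function $h_{xx}+k_\nu^2h$ is $e^{ikx}$ times a negligible function. We integrate
$$\partial_x\big(e^{ik_\nu x}(h_x-ik_\nu h)\big)=e^{ik_\nu x}(h_{xx}+k_\nu^2h)$$
vertically, starting from height $\frac14S\sgn k$, where $e^{i(k+k_\nu)x}$ is negligible. This gives $h_x\equiv ik_\nu h$ on the real axis. So, on $[10A,19A]$, our wave agrees up to a negligible error with the exact free solution
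$$\varphi(t,x)=\frac1{2\pi}\int\widehat g\Big(\frac\nu{2\eta}\Big)\,h(\nu,10A)\,e^{ik_\nu(x-10A)-ik_\nu^2t}\,d\nu.$$

The wave $\varphi$ is the convolution in time of the boundary data at $x=10A$ with an oscillatory integral. This integral has a Gevrey amplitude, and $\eta t_*=\Lambda^{1.35}$. Non-stationary phase shows that $\varphi(t)$ is negligible in $H^1$ outside the set
\begin{equation}\label{eq:cone}
\begin{cases}
|x|\le CNt_*&\text{if }|t|\le100t_*,\\
c|t|\le x\sgn(kt)\le CN|t|&\text{if }|t|\geq50t_*.
\end{cases}
\end{equation}

\textbf{Step 3: Gluing.} Let $\varphi^{\rm in}$ be the sum of the free waves with carrier $\Omega_2$, from both sides. Let $\varphi^{\rm out}$ be the sum of all of the others. For real $|t|\le90t_*$, we define $u$ by a partition of unity from three pieces:
\begin{itemize}
\item the function \eqref{eq:ansatz}, for $|x|\le A/4$;
\item the sum of the continued waves of the relevant side, for $A/8\le|x|\le19A$;
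\item the sum of the free waves of that side, for $|x|\geq10A$.
\end{itemize}
The pieces agree on the overlaps up to negligible errors. For $|x|\geq A/8$, the potentials $V*|u|^2$ and $G*|\check u|^2$ are negligible, by \eqref{eq:hole} and Lemma \ref{L:hole}. Hence $u$ solves \eqref{eq:u}, with $W=U*\rho$, up to $\OO(\beta^d)$ in $L^2(\R)$. By \eqref{eq:cone}, up to $\OO(\beta^d)$ in $H^1$,
\begin{equation}\label{eq:inout}
u=\begin{cases}
e^{-i\int_0^tc}\,\mathcal K_X(e^{it}Q)+\varphi^{\rm in},&t\le-50t_*,\\
e^{-i\int_0^tc}\,\mathcal K_X(e^{it}\Sigma_\vartheta)+\varphi^{\rm out},&t\geq50t_*.
\end{cases}
\end{equation}

\subsection{Balance of mass and energy:}
We now choose $\beta_1$ and $\beta_2$. The parameter $\vartheta$ does not depend on $\rho$. So we may take $\rho=\rho_0$, the normalized restriction of $Q^2$ to $|x|\le R$. Then $W$ does not depend on $t$.

Let $\varphi^{(j)}$ be the sum of the two free waves which come from $w^{(j)}$, and let $\gamma_j=\|\varphi^{(j)}\|_{L^2}^2$. We claim that
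\begin{equation}\label{eq:gamma}
e^{-CH}\le\gamma_j\le e^{CH}.
\end{equation}
By \eqref{eq:cont}, up to a negligible error, $\gamma_j$ is the modulus of the total flux of $w^{(j)}$ through $y=\pm A/8$. By \eqref{eq:far} and \eqref{eq:taylor},
$$\int e^{i\tau t}w^{(j)}(t,\pm A/8)\,dt\equiv\mathsf w^{-1}\Gamma_j^\pm(\tau)f_\tau(A/8)\qquad\text{for }|\tau-\Omega_j|\le\eta/2.$$
The other time frequencies are negligible. Since $\im(\bar f_\tau f_\tau')=k(1+o(1))$, Plancherel's theorem gives, up to a negligible error,
$$\gamma_j\sim\Omega_j^{-1/2}\sum_\pm\int_{|\tau-\Omega_j|\le\eta/2}|\Gamma_j^\pm(\tau)|^2\,d\tau.$$
The functions $\Gamma_j^\pm$ and their derivatives are moderate. So \eqref{eq:gamma} follows from Proposition \ref{P:emit}.

Up to $\OO(\beta^d)$, the function $u$ conserves its mass and the energy
$$\int|u_x|^2+W|u|^2+\tfrac12\big(V*|u|^2+G*|\check u|^2\big)|u|^2\,dx.$$
In both lines of \eqref{eq:inout}, these quantities split into a soliton part and a part from the free waves. By \eqref{eq:hole}, the free waves have only kinetic energy. We put
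$$F_j=\beta_j^2\gamma_j,\qquad E_j=\gamma_j^{-1}\|\partial_x\varphi^{(j)}\|_{L^2}^2=\Omega_j-1+o(1).$$
By \eqref{eq:first}, the mass and the energy of the soliton change by
$$F_2-F_1-F_3+\OO(\beta^3)\qquad\text{and}\qquad E_2F_2-E_1F_1-E_3F_3+\OO(\beta^3).$$
Both changes are continuous in $(F_1,F_2)$. Their main terms form an invertible affine map, which vanishes at
\begin{equation}\label{eq:balance}
F_2=\frac{E_3-E_1}{E_2-E_1}F_3,\qquad F_1=F_2-F_3.
\end{equation}
By \eqref{eq:gamma}, these values lie between $\beta^2e^{-CH}$ and $\beta^2e^{CH}$. Brouwer's theorem gives $(F_1,F_2)$ within $\OO(\beta^3)$ of \eqref{eq:balance}, at which both changes vanish. This fixes $\beta_1,\beta_2=\OO(\beta)$.

The mass of the soliton determines $\lambda$. At fixed mass, its energy determines its amplitude of oscillation, up to a negligible error. So the final soliton in \eqref{eq:inout} is the initial one, apart from a constant phase and a time delay $t_0=\OO(\beta^2)$.

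\subsection{The response of the trap:}
It remains to solve \eqref{eq:b} and to arrange that $\rho=|b|^2$. Let $\rho$ be admissible, and let $u$ be as above. We claim that, for $|x|\le A$,
\begin{equation}\label{eq:Psi}
\Psi(t,x)=\Psi(t,0)+\zeta q(x)+\widetilde\Psi(t,x)+\OO(\beta^d),
\end{equation}
where $\widetilde\Psi$ is a real even pulse. Moreover, its size and its Lipschitz constant in $\rho$ are $\OO(\beta^2)$. In particular, no non-zero carrier acts on $b$, so $b$ will not radiate.

By \eqref{eq:cont},
$$\partial_t(U''*|u|^2)=-U'''*\mathsf j(u)+\OO(\beta^d).$$
For $|x|\le A$, the kernel $U'''(x-x')$ is negligible unless $A\le|\re x'|\le5A$. In this region, $u$ is a sum of continued waves. A term of $\mathsf j(u)$ with two different carriers contains the factor $e^{\pm i(k(\tau)-k(\tau'))x'}$. We shift the contour by $S/4$ and use \eqref{eq:hole}. This gains $e^{-cS/N}$, so the term is negligible. The terms with equal carriers are pulses of size $\OO(\beta^2)$.

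Before the crossing, $\Psi_{xx}=\zeta/2+\OO(\beta^d)$. The same holds afterwards, because the soliton has recovered the mass $m$. We integrate the terms with equal carriers in $t$, and subtract $\chi$ times the final value, which is $\OO(\beta^d)$. The result is a pulse. Taking its even part and integrating twice in $x$ gives \eqref{eq:Psi}.

We now put $b=e^{it-i\int_0^t\Psi(\cdot,0)}(Q+Z_b)$. Then $Z_b$ must solve \eqref{eq:Z} with $\widetilde\Psi$ in place of $\Theta$, and we use the same iteration as before. Only the carrier $0$ occurs, and all functions are even. So $Z_b$ is slow and is negligible for $|x|\geq CR$, and we extend it smoothly by zero. The function $b$ solves \eqref{eq:b} up to $\OO(\beta^d)$. By conservation of mass, after the crossing it equals $Q$ times a phase, up to $\OO(\beta^d)$.

Let $\rho'$ be the restriction of $(Q+Z_b)(Q+Z_b)^*$ to $|x|\le CR$, normalized to have integral $m$. It is admissible, and it equals $|b|^2+\OO(\beta^d)$ for real $t$. The map $\rho\mapsto\rho'$ has Lipschitz constant $\OO(\beta^2)$. We iterate it $d$ times, starting from $\rho_0$.

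The resulting pair $(u,b)$ solves \eqref{eq:u}--\eqref{eq:b} for $|t|\le90t_*$, with error $\OO(\beta^d)$ in $L^2$. Passing from $\rho_0$ to $\rho$ changes the free waves by $\OO(\beta^3)$. Hence those with carrier $\Omega_j$ have total mass $F_j(1+o(1))$, and the others have mass $\OO(\beta^4)$.

\subsection{Repetition of the crossing and proof of Proposition \ref{P:conv}:}
Let $n_*=\lceil\mu/F_2\rceil$, and let $s_n=n(\pi/\omega+t_0)$ for $0\le n<n_*$. After half a period, the soliton returns to the origin with the opposite velocity. The system is invariant under reflection, time translation, and separate phase rotations of $u$ and $b$. So we take as the $n$-th crossing the pair $(u,b)(t-s_n,(-1)^nx)$. We choose its two phases so that its initial solitons continue the final solitons of the previous crossing. We denote its free waves by $\varphi_n^{\rm in}$ and $\varphi_n^{\rm out}$.

For $|t-s_n|\le90t_*$, we add to the first component of the $n$-th crossing the free wave
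$$\sum_{l<n}\varphi_l^{\rm out}+\sum_{l>n}\varphi_l^{\rm in}.$$
When $t$ is at least $50t_*$ away from every $s_n$, we use a simpler description. There $b$ is a soliton at rest, and $u$ is the oscillating soliton plus
$$\sum_{s_l<t}\varphi_l^{\rm out}+\sum_{s_l>t}\varphi_l^{\rm in}.$$

Let us check the errors. By \eqref{eq:hole}, any sum $\varphi$ of our free waves satisfies $V*|\varphi|^2=G*|\check\varphi|^2=0$ exactly. By \eqref{eq:cone} and \eqref{eq:tune}, the added waves are separated from the trap, from the solitons, and from the waves of the current crossing. Each of the remaining interactions is therefore negligible. Their number is polynomial in $n_*\le\beta^{-2}e^{CH}$, so their sum is negligible too. Between crossings, the soliton stays in the region where the trap is harmonic, and it is far from its mirror image. There, \eqref{eq:kohn} shows that its error is negligible.

By \eqref{eq:inout}, the two descriptions agree up to $\OO(\beta^d)$ where both apply. We join them by cut-offs in time, on the intervals $60t_*\le|t-s_n|\le70t_*$. Finally, we translate $[-80t_*,s_{n_*-1}+80t_*]$ to $[0,T]$. Then $\beta^{-1}\le T\le\beta^{-3}\le\exp(N^{207})$, and the error is $\OO(\beta^d)\le T^{-p}$.

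Free waves from different crossings have negligible inner products. Indeed, these products are constant in time, and \eqref{eq:cone} separates the two waves at the time of either crossing. So their masses add. In particular, the $H^1$ norms are moderate, and we have a $p$-approximate solution.

Let $\varphi_j$ be the sum of all free waves with carrier $\Omega_j$. We evaluate it at $t=0$ if $j=2$, and at $t=T$ otherwise. Its mass is $n_*F_j(1+o(1))$, and \eqref{eq:balance} gives the three limits in (b). The other free waves have total mass $\OO(\beta^2)$ and frequencies $O(N)$. The solitons have size $O_{n,M}(1)$ in $H^n$. This proves Proposition \ref{P:conv}. \qed

\section{Appendix A: The lower bound on the emission.}

We prove Proposition \ref{P:emit}. In Steps 1 and 2, we work at $z=0$ and $\zeta=0$, where $V=V_b$.

\textbf{Step 1: The Fourier tail of the soliton.} Consider the functional $\int|f'|^2+\frac12(V_b*f^2)f^2$ on real even $f$ of mass $m$. By the facts in Section 2, $Q$ is its strict minimizer in an $H^1$ neighborhood of $Q_*$ which does not depend on $B$.

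We replace $\widehat Q$ by $|\widehat Q|$. This preserves the mass. It does not increase the distance to $Q_*$, since $\widehat{Q_*}>0$. It does not increase the functional, since $\widehat{V_b}\le0$. Hence $\widehat Q\geq0$.

As $Q$ is close to $Q_*$, both $\widehat Q$ and $\widehat{Q^2}$ are bounded from below on $[-2,2]$. The equation for $Q$ reads
$$2\pi(1+\xi^2)\widehat Q=\big(-\widehat{V_b}\,\widehat{Q^2}\big)*\widehat Q,$$
and $-\widehat{V_b}=1$ on $[1,2]$. So $\min_{[0,n+1]}\widehat Q\geq cn^{-2}\min_{[0,n]}\widehat Q$ for $n\geq2$. It follows that
\begin{equation}\label{eq:tail}
\widehat{Q^2}(\xi)\geq e^{-C|\xi|\log|\xi|}\qquad\text{for }|\xi|\geq2.
\end{equation}

\textbf{Step 2: The Fourier tail of $\varrho$.} Fix $j$ and $\tau=\Omega_j$, and drop the index $j$ from $K$ and $K'$. A dot denotes $\partial_{z_j}$ at $z=0$. We put
$$\Xi=V_j*Q^2,\qquad\mathfrak a=\|\widehat\Xi\|_{L^1},\qquad\mathfrak b=e^{-\Lambda}\sup_{||\xi|-K'|\le1}|\widehat{\varrho_\tau}(\xi)|.$$
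By Step 1, $\widehat\Xi\geq0$ and $\mathfrak a\geq e^{-H/2}$.

For a Schwartz function $\vec h$, we have
$$\mathcal A(\tau)(e^{-iKy}\vec h)=e^{-iKy}\big(K^2+2iK\partial_y-\Delta+1+V*Q^2-\tau\mathcal J\big)\vec h+O(K^{-\infty}).$$
The non-local term is part of the remainder, because $\widehat{V_b}$ has compact support. We solve in powers of $K^{-1}$, and use that $\mathcal R(\tau)$ is bounded from $L^1$ to $L^\infty$. This gives
\begin{equation}\label{eq:par1}
\mathcal R(\tau)(e^{-iKy}Q\mathbf 1)=K^{-2}e^{-iKy}Q\mathbf 1+O(K^{-3}e^{-|y|/2})+O(K^{-10}).
\end{equation}

Differentiating the equation for $Q$ gives $\mathcal A(0)(\dot Q\mathbf 1)=-\Xi Q\mathbf 1$. The operator $\mathcal A(0)$ is invertible on even multiples of $\mathbf 1$. The function $\Xi Q$ is a superposition of the $Q\cos(\xi y)$ with $|\xi-K'|\le1$. The same expansion therefore gives
\begin{equation}\label{eq:par2}
\dot Q=-K^{-2}\Xi Q+o(\mathfrak aK^{-2})\,e^{-|y|/2}.
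\end{equation}

Next, $\dot\psi_\tau=-\mathcal R(\tau)\dot{\mathcal M}\psi_\tau$, where
$$\dot{\mathcal M}\psi_\tau=\Xi\psi_\tau+Q\,(V_j*\varrho_\tau)\mathbf 1+O_{L^1}(\mathfrak aK^{-2}).$$
The last term collects the contributions of $\dot Q$, and the middle term is $O_{L^1}(\mathfrak b)$. By the symmetry of $\mathcal R(\tau)$,
$$\partial_{z_j}\widehat{\varrho_\tau}(K)=\big\langle e^{-iKy}\dot Q\mathbf 1,\psi_\tau\big\rangle-\big\langle\mathcal R(\tau)(e^{-iKy}Q\mathbf 1),\dot{\mathcal M}\psi_\tau\big\rangle.$$
We insert \eqref{eq:par1}, \eqref{eq:par2} and $\psi_\tau=(e^{-iky},0)+O(\Omega_1^{-1/2})$. We also use that the interval of integration has length $2A\le K^2$. The result is
$$K^2\,\partial_{z_j}\widehat{\varrho_\tau}(K)=-2\,\widehat{\Xi Q}(K')+O(\Omega_1^{-1/2}\mathfrak a)+o(\mathfrak a)+O(\mathfrak b),$$
with absolute constants in the $O$ terms. By positivity, $\widehat{\Xi Q}(K')\geq c\,\mathfrak a$ with an absolute $c>0$.

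For large $\Omega_1$, we conclude that either $\mathfrak b\gtrsim\mathfrak a$, or $|\partial_{z_j}\widehat{\varrho_\tau}(K)|\gtrsim K^{-2}\mathfrak a$. In the second case, we apply Cauchy's estimate in $z_j$. In both cases, we find $\xi_j=K_j+O(\sqrt{\Omega_j})$ and a sign $\epsilon_j$ such that
\begin{equation}\label{eq:seed}
|\widehat{\varrho_{\Omega_j}}(\epsilon_j\xi_j)|\geq e^{-H}\qquad\text{for some $z$ with all }|z_i|\le1.
\end{equation}

\textbf{Step 3: Continuation in $z$ and $v$.} We keep $\zeta=0$ and consider the six functions
$$\widehat{Q^2}(\xi_j),\qquad\widehat{\varrho_{2v\xi_j}}(\epsilon_j\xi_j),\qquad j=1,2,3.$$
We regard them as functions of $z$ and of $\Lambda^{1.9}(v-\Lambda^{-1})$, in the polydisc of radius $4$. There $|2v\xi_j-\Omega_j|\le\eta$, so they are holomorphic and bounded.

By \eqref{eq:tail}, the first three are at least $e^{-H}$ at $z=0$. By \eqref{eq:seed}, each of the other three has modulus at least $e^{-H}$ at a point with $v=\Omega_j/(2\xi_j)=\Lambda^{-1}+O(\Lambda^{-2})$. Lemma \ref{L:small} gives real $z$ and $v$, in the required ranges, at which all six have modulus at least $e^{-CH}$.

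For $\zeta=0$, we have $X=vt$. Since $\widehat{G_j}(\xi_j)=1$, integration in $t$ gives
$$\Gamma_j^{\epsilon_j}(2v\xi_j)\equiv\frac1{2v}\,\widehat{Q^2}(\xi_j)\,\widehat{\varrho_{2v\xi_j}}(\epsilon_j\xi_j).$$
So the claimed bound holds at $\zeta=0$.

\textbf{Step 4: Continuation in $\zeta$.} We fix these $z$ and $v$. The three numbers $\Gamma_j^{\epsilon_j}(2v\xi_j)$ are holomorphic for $|\zeta|\le4\Lambda^{-5.2}$. On the interval of integration, $|\im X|\lesssim v|\zeta|t_*^3\lesssim\Lambda^{-0.05}$. Also, $G_j*Q^2$ has exponential type $O(\Lambda^{1.01})$. Hence the three numbers are moderate. A second application of Lemma \ref{L:small} gives $\zeta\in[\Lambda^{-5.2},2\Lambda^{-5.2}]$ at which all of them have modulus at least $e^{-CH}$. \qed

\end{document}
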